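\documentclass[reqno,11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{step}{Step}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\HH{{\mathbb H}}
\newcommand\bbP{{\mathbb P}}
\newcommand\bP{{\mathbf P}}
\newcommand\cA{{\mathcal A}}
\newcommand\cC{{\mathcal C}}
\newcommand\cG{{\mathcal G}}
\newcommand\cL{{\mathcal L}}
\newcommand\cO{{\mathcal O}}
\newcommand\tmix{{\rm T_{mix}}}
\newcommand\osc{{\rm osc}}
\newcommand\List{{\rm List}}
\newcommand\one{{\mathbf 1}}
\newcommand\zero{{\mathbf 0}}

\begin{document}

\title[Random-cluster dynamics at the first-order transition]{Polynomial mixing of random-cluster dynamics at the first-order transition in dimension $d\ge3$: a moving barrier approach}
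\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the heat bath dynamics of the random-cluster model on $\ZZ^d$, $d\ge3$, with large cluster weight $q$, at the point where the ordered and disordered phases coexist. For both free and wired boundary conditions we show that the mixing time in any subset of a cube of side $L$ is at most $L^\alpha$, where $\alpha$ depends only on $d$. This proves a conjecture stated by Gheissari and Sinclair \cite{GS}; the previous bound was $\exp(O(L^{d-1}))$. It follows that the Swendsen--Wang dynamics of the critical Potts model with free or monochromatic boundary conditions mixes in polynomial time. Following Caputo, Martinelli and Toninelli \cite{CMT}, we use monotonicity to compare the dynamics with a barrier which crosses the system in small steps. The barrier is an order--disorder interface on a helical quotient of $\ZZ^d$. We control it by a Peierls estimate which rests on the FKG lattice condition and requires no symmetry between the phases.
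\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

When several pure phases coexist, a local stochastic dynamics can pass from one to another only by moving an interface across the system. On a torus the interface must first be created, which takes an exponentially long time. If the boundary conditions select one phase, the interface is present from the start, and it is expected to shrink by mean curvature in a time of order $L^2$, where $L$ is the size of the system. At positive temperature even a polynomial bound is hard to obtain. The question also matters in computer science, since these Markov chains are the standard samplers of the corresponding Gibbs measures.

The most studied example is the low-temperature Ising model with plus boundary conditions. In two dimensions, the bounds $\exp(L^\epsilon)$ of \cite{MT} and $L^{O(\log L)}$ of \cite{LMST} were recently improved to a polynomial by Ganguly and Gheissari \cite{GG}. Their proof uses the Ornstein--Zernike description of the planar interface as a random walk.

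A second example, in which no symmetry relates the phases, is the random-cluster model with large $q$ at its transition point. There an ordered and a disordered phase coexist \cite{KS,LMMRS}, and they are selected by wired and free boundary conditions respectively. On the torus, the Swendsen--Wang dynamics has mixing time exponential in $L^{d-1}$ \cite{BCT}. For free or wired boundary conditions and $d=2$, Gheissari and Lubetzky \cite{GL} proved the bound $\exp(L^{o(1)})$. For $d\ge3$, to our knowledge, nothing better than the crude bound $\exp(O(L^{d-1}))$ was available. Gheissari and Sinclair \cite{GS} state the conjecture that the mixing time is polynomial, and show that this would give an almost linear time sampler on the torus.

In this paper we prove the conjecture for every $d\ge3$ and all large real $q$; see Theorem \ref{th:mix}. The region may have any shape, and the exponent does not depend on $q$. Corollaries \ref{cor:sw} and \ref{cor:torus} give the consequences for the Swendsen--Wang dynamics and for the torus.

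The scheme of the proof comes from the work of Caputo, Martinelli and Toninelli \cite{CMT} on monotone surfaces and SOS interfaces. They do not follow the true interface, which may be very irregular. Instead they dominate it by a regular barrier and lower the barrier in small steps, each of which requires only equilibrium estimates and relaxation on a much smaller scale. We do the same with a barrier which is almost flat and is dragged by a very weak external field, rather than by its curvature.

The difficulty in dimension $d\ge3$ is that a flat interface is rigid. It advances through the motion of a step, which for $d\ge 4$ advances through the motion of a step within the step, and so on. We avoid analysing this hierarchy by rolling $\ZZ^d$ into a helix. The result is a two-dimensional cylinder with additional long edges, on which the whole interface is a single curve. The equilibrium properties of this curve (Theorem \ref{th:eq}) follow from a Peierls estimate, which we obtain by sorting many translated copies of the system. This estimate plays the role of the chessboard estimate in \cite{KS}, but it applies to non-integer $q$ and in the presence of an interface.

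Several other ingredients have a history. The sorting argument uses the $2n$-functions theorem \cite{RS,AK}, which was applied to partition functions of graph covers in \cite{Ru}. Taking minima and maxima of translates is a classical device for ground states, see e.g.\ \cite{CL}. The colouring of clusters and its monotonicity go back to \cite{CM,Ha}. Our paths between two samples combine the encoding of \cite{JS} with the exchange of disagreement clusters of \cite{vdB}. Restricting attention to typical configurations and changing the domain one vertex at a time are also central in \cite{GG}.

We do not obtain the conjectured exponent $2$, and our $\alpha$ is large. The values of $q$ for which the transition is of first order but $q$ is not large are also left open.

\subsection{Generalities and notation}

For an irreducible reversible continuous-time Markov chain on a finite set, with semigroup $P_s$ and invariant measure $\pi$, we let
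\[
\tmix=\inf\{s>0:\ \max_\xi\|P_s(\xi,\cdot)-\pi\|\le(2e)^{-1}\},
\]
where $\|\cdot\|$ is the total variation distance. The spectral gap is at least $1/\tmix$.

The dimension $d\ge3$ is fixed. Positive constants $c,C$ depend only on $d$ and may change from line to line. We always take $q$ large in terms of $d$, and then $L$ large in terms of $d$ and $q$. We set
\[
R=\lceil a\log L/\log q\rceil,\qquad\text{so that}\qquad L^a\le q^R\le L^{a+1}.
\]
The number $a=a(d)$ is chosen at the very end, and $c,C$ do not depend on it. A quantity is \emph{negligible} if it is at most $L^Cq^{-cR}$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. Finally, $\partial K$ is the set of edges with exactly one endpoint in the vertex set $K$.

\section{The random-cluster model at the transition point}

Let $\Lambda\subset\ZZ^d$ be finite. For \emph{free} boundary conditions, let $E$ be the set of edges with both endpoints in $\Lambda$. For \emph{wired} boundary conditions, let $E$ be the set of edges with at least one endpoint in $\Lambda$, and identify all vertices outside $\Lambda$. A configuration is a set $\omega\subset E$ of open edges, and $k(\omega)$ is its number of clusters. The critical random-cluster measure is
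\[
\pi(\omega)\propto t_c^{|\omega|}q^{k(\omega)},\qquad t_c=p_c/(1-p_c),
\]
where $p_c=p_c(d,q)$ is the transition point on $\ZZ^d$.

Let $\phi^0,\phi^1$ be the free and wired infinite-volume measures at $p_c$. From the theory of the first-order transition (\cite{LMMRS}; see also \cite[Section 7.5]{Gr} and \cite{BCT}) we use only that, as $q\to\infty$,
\begin{equation}\label{eq:facts}
\frac{\log t_c}{\log q}\to\frac1d,\qquad \phi^0(e\text{ is open})\to0,\qquad \phi^1(0\leftrightarrow\infty)\to1 .
\end{equation}

\subsection{Heat bath dynamics}

Each edge $e\in E$ is updated at rate one, and is declared open with probability $c_e(\omega)$. The odds $c_e/(1-c_e)$ equal $t_c$ if the endpoints of $e$ are connected in $\omega\setminus e$, and $t_c/q$ otherwise. Writing $\omega_e$ for the indicator of $e\in\omega$, the generator is
\[
\cL f=\sum_{e\in E}(c_e-\omega_e)\nabla_ef,\qquad \nabla_ef(\omega)=f(\omega\cup e)-f(\omega\setminus e).
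\]
The chain is reversible with respect to $\pi$.

\subsection{Monotonicity}

The functions $c_e$ are increasing. Hence the evolutions from all initial conditions can be coupled so as to preserve their order, and $P_s$ maps increasing functions to increasing functions. Let $\one$ and $\zero$ be the all-open and all-closed configurations. Given $T>0$, define
\begin{equation}\label{eq:u}
u=\frac1T\int_0^TP_sf\,ds,\qquad f(\omega)=|\omega|/|E| .
\end{equation}
Then $u$ is increasing, $0\le u\le1$ and $|\cL u|\le1/T$. The probability that the evolutions from $\one$ and $\zero$ differ at time $s$ is non-increasing in $s$, and it is at most $|E|\,(P_sf(\one)-P_sf(\zero))$. Therefore
\begin{equation}\label{eq:couple}
\max_\xi\|P_T(\xi,\cdot)-\pi\|\le|E|\,\big(u(\one)-u(\zero)\big).
\end{equation}

\subsection{Mixing time upper bound}

\begin{theo}\label{th:mix}
For every $d\ge3$ there exist $q_0$ and $\alpha$ such that the following holds for every real $q\ge q_0$ and all $L$ large enough. For every $\Lambda\subset\{1,\dots,L\}^d$, the heat bath dynamics at $p_c$ with free or wired boundary conditions satisfies
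\[
\tmix\le L^\alpha .
\]
\end{theo}

For integer $q$, Ullrich \cite{Ul} proved that on every graph the spectral gap of the Swendsen--Wang dynamics is at least that of the discrete-time single-bond dynamics. The latter is at least $|E|^{-1}$ times the gap of $\cL$, up to a factor depending on $p$ and $q$. Every configuration has probability at least $\exp(-O(L^d))$, so we obtain:

\begin{cor}\label{cor:sw}
For $d\ge3$ and integer $q\ge q_0$, the Swendsen--Wang dynamics of the critical $q$-state Potts model in $\Lambda\subset\{1,\dots,L\}^d$, with free or monochromatic boundary conditions, has mixing time $O(L^{\alpha+2d})$.
\end{cor}

Consider next the discrete-time heat bath chain at $p_c$ on a torus with $n$ vertices. Start it from $\one$ with probability $q/(q+1)$ and from $\zero$ otherwise. For large $q$, \cite[Theorems 1.3 and 1.4]{GS} bound its mixing time from this initial law by $O(n\log n)$ times the larger of the free and wired mixing times in a cube of side $O(\log n)$. The resulting estimate there is $n^{O((\log n)^{d-2})}$. Theorem \ref{th:mix} gives instead:

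\begin{cor}\label{cor:torus}
For $d\ge3$ and $q$ large, this chain mixes in $O(n(\log n)^C)$ steps.
\end{cor}

\section{A coloured model on a helical cylinder}

This section defines the barrier. Set
\begin{equation}\label{eq:scales}
h=L^{-d},\qquad t=t_c\exp(-L^{-d-1}),\qquad M=L^{d+4},\qquad H=M^{d-1}.
\end{equation}
By \eqref{eq:facts} we have $q^{0.9/d}\le t\le t_c\le q$.

Let $\HH$ be the graph with vertices $v=(x,y)\in(\ZZ/M\ZZ)\times\ZZ$, in which $v$ is joined to $v\pm g_i$, where
\[
g_1=(1,0),\qquad g_i=(0,M^{i-2})\quad(2\le i\le d).
\]
The map $z\mapsto\sum_i z_ig_i$ is a covering of $\HH$ by $\ZZ^d$. It embeds each cube of side at most $M/2$ as an induced subgraph, and we identify such cubes with their images. In particular, $\Lambda$ and $B:=\{-L,\dots,2L\}^d$ are subsets of $\HH$, at heights $|y|\le 4LM^{d-2}\ll H$.

A \emph{plaquette} is the image of a unit square. A \emph{slice} is a set $\{x=\text{const}\}$ and a \emph{row} is a set $\{y=\text{const}\}$. The \emph{sheet} is the graph with the same vertices as $\HH$ and only the edges parallel to $g_1$ and $g_2$. It is an ordinary square lattice on a cylinder.

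\subsection{The measures}

We work on $\HH_N=\{|y|\le N\}$, where $N$ will be extremely large. A coloured configuration is a set $\omega$ of edges of $\HH_N$ together with a union $V$ of clusters of $\omega$. The vertices of $V$ are \emph{red} and the others are \emph{grey}. A grey vertex with no open edge is \emph{void}. For a set $F$ of vertices let
\[
\nu_F(\omega,V)\propto t^{|\omega|}\,(q-1)^{\#\{\text{grey clusters}\}}\,e^{h|V\cap F|}.
\]
We use two marginals of this measure.

Given $\omega$, the clusters are coloured independently, and a cluster $\cC$ is red with probability $e^{h|\cC\cap F|}/(q-1+e^{h|\cC\cap F|})\ge1/q$. Under the law of $\omega$, the conditional odds that an edge $e$ is open equal $t$ if its endpoints are connected in $\omega\setminus e$. Otherwise they equal
\begin{equation}\label{eq:odds}
t\Big[\frac1q+\frac q{q-1}\Big(r-\frac1q\Big)\Big(r'-\frac1q\Big)\Big]\in[t/q,t],
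\end{equation}
where $r,r'$ are the probabilities that the two clusters are red. The formula remains valid when some vertices are conditioned to be red, with $r=1$ for their clusters. The odds increase with $\omega$, so the usual stochastic comparisons hold (cf.\ \cite{BBCK}). For $F=\emptyset$ the law of $\omega$ is the free random-cluster measure.

The \emph{state} of a coloured configuration is $s=(V,\zeta)$, where $\zeta$ is the set of open edges between grey vertices. Given $s$, the edges with both endpoints in $V$ are open independently with probability $t/(1+t)$. If $e(V)$ is the number of such edges, the law of $s$ is $w_F(s)/Z_F$, where
\begin{equation}\label{eq:w}
w_F(s)=(1+t)^{e(V)}\,t^{|\zeta|}\,(q-1)^{|V^c|-{\rm rk}(\zeta)}\,e^{h|V\cap F|}.
\end{equation}
Here ${\rm rk}(\zeta)$ is the size of a spanning forest of $\zeta$. Changing one colour or one edge changes \eqref{eq:w} by a factor at most $q^C$.

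\subsection{Contours and sparse sets}

Consider the dual edges of the sheet which separate a red vertex from a grey one, oriented with red on their right. Link them into paths, turning right whenever four of them meet. These paths are the \emph{contours}. After rounding corners they are disjoint simple curves.

A contour is \emph{tight} if it winds around the cylinder and each of its arcs with $n\ge R$ steps advances by at least $n/2$ in the direction $g_1$. A tight contour has at most $2M$ steps. Moreover,
\begin{equation}\label{eq:arc}
\text{its visits within horizontal distance $2R$ of a given slice lie in one arc of at most $10R$ steps.}
\end{equation}
Indeed, fix a point of the contour next to the slice, and take any other such visit. The two arcs between them have advances larger than $-R$ which add up to $M$. So one of them advances by at most $2R+1$, and it has at most $4R+2$ steps.

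We shall cover the deviations from a pure phase by \emph{objects} of two kinds.
\begin{itemize}
\item A \emph{flat} object of size $n<R$ is an oriented closed path of $n$ distinct dual edges of the sheet. Its vertices are those which it encloses.
\item A \emph{solid} object of size $n<R$ is a nonempty subset $K$ of a cube of side $R$ such that $\partial K$ has $n$ edges and is connected. Here two edges are adjacent if they belong to a common plaquette.
\end{itemize}
An object of size $n$ has $\ell^\infty$ diameter at most $n$, and at most $C^n$ objects of size $n$ contain a given vertex. An object of size $n$ also has at most $n$ vertices in each slice, since the row through each of them crosses its boundary.

\begin{definition}
A random family $\cO$ of objects is \emph{dilute} if any given distinct objects of total size $n$ all belong to $\cO$ with probability at most $q^{-cn}$. A random subset of $\{|y|\le10H\}$ is \emph{sparse} if it can be coupled with a dilute family which covers it w.o.p.
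\end{definition}

The union of two dilute families, coupled in any way, is dilute with a smaller $c$. Indeed, one of the two must contain a subfamily of total size at least $n/2$, and there are at most $2^n$ subfamilies. Consequently the union of two sparse sets is sparse, under any coupling.

\subsection{Equilibrium shape of the barrier}

Let $F_k=\{y\le k\}$, $\nu_k=\nu_{F_k}$ and $W_k=\{|y-k|\le6H\}$. Under $\nu_k$, we say that the \emph{interface} $\Gamma$ exists if exactly one tight contour lies in $\{|y-k|\le3H\}$; then $\Gamma$ is this contour. A vertex of $W_k$ is \emph{excited} if it lies below $\Gamma$ and is not red, or if it lies above $\Gamma$ and is not void.

\begin{theo}\label{th:eq}
For $N$ large enough, depending on $L$ and $q$, the following hold for all $|k|\le4H$.
\begin{enumerate}[(i)]
\item Under $\nu_\emptyset$, the set of non-isolated vertices of $W_0$ is sparse.
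\item Under $\nu_k$, the interface exists w.o.p.\ and the set of excited vertices is sparse.
\item The law of $\Gamma-kg_2$ under $\nu_k$ is at negligible total variation distance from the law of $\Gamma$ under $\nu_0$.
\end{enumerate}
\end{theo}

\section{Strategy of the proof}

By \eqref{eq:couple} we must show that $u(\one)$ is close to $u(\zero)$. We view $u$ as a function of the edges of $\HH_N$ and follow the averages $\nu_k(u)$ as $k$ decreases from $4H$ to $-4H$. At the beginning $\Lambda$ lies deep in the ordered phase, and at the end it lies deep in the disordered phase.

\begin{step}
Lowering the barrier by one row hardly changes the average of $u$.
\end{step}

\begin{step}
The average of $u$ is close to $u(\one)$ in the ordered phase, and close to $u(\zero)$ in the disordered phase.
\end{step}

These are Propositions \ref{prop:step} and \ref{prop:ends} below. The comparison between the dynamics and the barrier takes the following form. Since $u$ is increasing and almost harmonic, it is almost subharmonic for every dynamics that dominates ours, and almost superharmonic for every dynamics dominated by ours. In either case its Dirichlet form is at most $1/T$. Free and wired boundary conditions are extremal, so $u$ is almost insensitive to local changes under all the barrier measures at once.

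For Step 1 it remains to join a sample of $\nu_k$ to a sample of $\nu_{k-1}$ by local changes, through states which are not too unlikely. The curve $\Gamma$ fluctuates, so we couple the samples in such a way that their interfaces are translates of each other. Each component of the set where they differ then has $O(R)$ vertices in each slice. Exchanging the two samples one component at a time, and within a component slice by slice, costs only a factor $q^{O(R)}=L^{O(1)}$.

The scales \eqref{eq:scales} are chosen as follows. The field $h$ is so weak that its total effect inside $\Lambda$ is bounded. The shift from $t_c$ to $t$ is weaker still, so the red ordered phase prevails in $F$ and the disordered phase prevails outside $F$. The period $M$ is so large that these volume effects dominate all surface effects.

\section{The barrier: Proof of Theorem \ref{th:eq}}

By monotonicity, the law of $\omega$ converges as the finite graph increases to $\HH$, and the limit does not depend on the exhaustion. A band of $M^{d-2}$ consecutive rows has conditional probability bounded away from zero of being entirely void. Such a band is crossed by no cluster and no contour. Hence the coloured measures converge locally as well, and in the limit all clusters and contours are finite.

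Let $\nu^\infty$ and $\nu^\infty_\emptyset$ be the limits of $\nu_0$ and $\nu_\emptyset$. The limit of $\nu_k$ is the translate of $\nu^\infty$ by $kg_2$, which proves (iii). It also shows that it is enough to prove (i) for $\nu^\infty_\emptyset$ and (ii) for $\nu^\infty$.

\subsection{A Peierls estimate}

For subsets $X_1,\dots,X_n$ of a finite set, let $X_{[j]}$ be the set of points which lie in at least $j$ of them. The $2n$-functions theorem \cite{RS,AK} states the following. If nonnegative set functions $f_i,f_j'$ satisfy $\prod_if_i(X_i)\le\prod_jf'_j(X_{[j]})$ for all $X_1,\dots,X_n$, then
\[
\prod_i\sum_Xf_i(X)\le\prod_j\sum_Xf'_j(X).
\]
For a set $S$ of oriented edges, let $\cA(S)$ be the event that each of them has a red tail and a grey head.

\begin{lemma}\label{lem:sort}
In $\HH_N$, let $G_1,\dots,G_n$ be sets of vertices and let $S_1,\dots,S_n$ be sets of oriented edges. Let $m_{vv'}$ be the number of $i$ with $(v,v')\in S_i$, and let $m$ be the sum of $\min(m_{vv'},m_{v'v})$ over all unoriented edges. Then
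\[
\prod_iZ_{G_i}\,\nu_{G_i}(\cA(S_i))\le(1+t)^{-m}\prod_jZ_{G_{[j]}} .
\]
\end{lemma}

\begin{proof}
Encode a state by the set $X=V^c\cup\zeta$, and give weight zero to sets which do not encode a state. Take states $X_i\in\cA(S_i)$. An edge belongs to no more of the $X_i$ than either of its endpoints. Hence $X_{[j]}$ is again a state, with red set $V_{[n+1-j]}$. We compare the four factors of \eqref{eq:w} in
\[
\prod_iw_{G_i}(X_i)\qquad\text{and}\qquad\prod_jw_{G_{[n+1-j]}}(X_{[j]}).
\]

Sorting does not change the sums of $|\zeta|$ and of $|V^c|$. It can be carried out by repeatedly replacing two sets with their union and intersection. Since the rank is submodular, the sum of the ranks does not increase. Counting vertex by vertex gives $\sum_i|V_i\cap G_i|\le\sum_j|V_{[j]}\cap G_{[j]}|$.

Finally, fix an edge $vv'$. Suppose that $n_{11}$ of the sets $V_i$ contain both endpoints, $n_{10}$ contain only $v$, and $n_{01}$ contain only $v'$. After sorting, $n_{11}+\min(n_{10},n_{01})$ sets contain both. Since $n_{10}\ge m_{vv'}$ and $n_{01}\ge m_{v'v}$, the sum of $e(V)$ increases by at least $m$.

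Thus the first product is at most $(1+t)^{-m}$ times the second, and the $2n$-functions theorem applies.
\end{proof}

The case $n=2$ has two consequences. First,
\begin{equation}\label{eq:ZZ}
Z_FZ_{F'}\le Z_{F\cup F'}Z_{F\cap F'} .
\end{equation}
Second, $w_F$ satisfies the FKG lattice condition as a function of $X$, so the red set is positively associated under $\nu_F$.

\begin{lemma}\label{lem:peierls}
For every finite set $S$ of oriented edges,
\begin{equation}\label{eq:P0}
\nu^\infty_\emptyset(\cA(S))\le(1+t)^{-|S|/2}.
\end{equation}
If $S$ lies in the sheet and has $n_\pm$ edges pointing along $\pm g_2$, then
\begin{equation}\label{eq:P1}
\nu^\infty(\cA(S))\le(1+t)^{-(|S|-|n_+-n_-|)/2}.
\end{equation}
\end{lemma}

\begin{proof}
We start with \eqref{eq:P1}. Let $S'$ be the image of $S$ under the automorphism $(x,y)\mapsto(-x,y)$. Apply Lemma \ref{lem:sort} to the $2M\ell$ translates of $S$ and $S'$ by the vectors $(x,k)$ with $1\le k\le\ell$, using the field set $F_k$ for each of them. The field sets are nested, so sorting only permutes them and the partition functions cancel. As $N\to\infty$, each probability tends to $\nu^\infty(\cA(S))$.

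Consider an edge of the sheet at height between $\ell_0$ and $\ell-\ell_0$, where $\ell_0$ is large in terms of $S$. If it is parallel to $g_1$, each of its orientations occurs $|S|-n_+-n_-$ times. If it is parallel to $g_2$, its orientations occur $2n_+$ and $2n_-$ times. Hence
\[
\nu^\infty(\cA(S))^{2M\ell}\le(1+t)^{-M(\ell-2\ell_0)(|S|-|n_+-n_-|)},
\]
and we let $\ell\to\infty$.

For \eqref{eq:P0} take all field sets empty, and let $S'$ be the image of $S$ under $v\mapsto-v$. Each orientation of an edge then occurs as many times as there are edges of $S$ parallel to it, and the same computation applies.
\end{proof}

Under $\nu^\infty_\emptyset$, each cluster is red with probability $1/q$, independently given $\omega$. Therefore \eqref{eq:P0} implies
\begin{equation}\label{eq:P2}
\nu^\infty_\emptyset\big(\text{some union of $j$ clusters contains all tails and no head of }S\big)\le q^j\,2^{|S|}(1+t)^{-|S|/2}.
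\end{equation}

\subsection{Selection of the phases}

\begin{lemma}\label{lem:trials}
Let $Q_1,\dots,Q_L$ be cubes of side $L^{d+2}$ at mutual distances at least $L$. Choose $v_j$ uniformly in $Q_j$, independently of everything else. If all the cubes lie in $F$, then w.o.p.\ under $\nu_F$ at least $L/2$ of the $v_j$ are red. If all are disjoint from $F$, then w.o.p.\ at least $L/2$ of the $v_j$ are void. The bounds are uniform in large $N$.
\end{lemma}

\begin{proof}
Let $Q$ be one of the cubes, and condition on the colours outside $Q$ and on the edges not meeting $Q$. We show that the expected fraction of red, respectively void, vertices of $Q$ is at least $0.9$. A binomial tail bound then concludes the proof.

Let $\Phi(t',h')$ be the logarithm of the conditional partition function, divided by $|Q|$, with edge weight $t'$ and field $h'$ in $Q$. It is convex in $(\log t',h')$. Closing the edges of $\partial Q$ shows that, up to an additive constant, $\Phi$ differs by $O(L^{-d-2}\log q)$ from its analogues $\Phi^0$ and $\Phi^1$ for free and all-red boundary conditions.

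If $Q\cap F=\emptyset$, the expected number of open edges meeting $Q$, divided by $|Q|$, is at most
\[
\frac{\Phi(t_c,0)-\Phi(t,0)}{L^{-d-1}}=\frac{\Phi^0(t_c,0)-\Phi^0(t,0)}{L^{-d-1}}+o(1)\le d\,\phi^0(e\text{ is open})+o(1),
\]
as $L\to\infty$. Moreover, an isolated vertex is grey with probability $1-1/q$.

If $Q\subset F$, the expected fraction of red vertices is at least
\[
\frac{\Phi(t,h)-\Phi(t,0)}h=\frac{\Phi^1(t_c,h)-\Phi^1(t_c,0)}h+o(1)\ge\phi^1(0\leftrightarrow\infty)+o(1).
\]
In both displays the last step uses convexity and monotonicity in the domain. The claim follows from \eqref{eq:facts}.
\end{proof}

\subsection{Proof of part (i)}

We work under $\nu^\infty_\emptyset$. By \eqref{eq:P2} with $j=1$, w.o.p.\ no cluster boundary contains a connected set of $R$ edges which meets $W_0$. On this event, let $\cC$ be a cluster and let $\Sigma$ be a connected component of $\partial\cC$ which meets $W_0$. Then $\Sigma$ lifts to $\ZZ^d$ and contains an even number of edges of every plaquette. Hence $\Sigma=\partial K$ for a solid object $K$.

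Whenever the boundary of a solid object $K$ is a component of $\partial\cC$, either $\cC\subset K$ or $\cC\cap K=\emptyset$. We call $K$ a \emph{hull} of $\cC$ in the first case and a \emph{hole} in the second. A cluster has at most one hull. Indeed, the highest vertices of a hull belong to $\cC$, so its boundary contains the upward edges at the highest vertices of $\cC$.

\smallskip\noindent\emph{The hulls of clusters with at least two vertices form a dilute family.}
Such a hull contains two adjacent vertices, so its size is at least $4d-2\ge10d/3$. Suppose that distinct objects $K_1,\dots,K_m$ of total size $n$ are hulls of such clusters $\cC_1,\dots,\cC_m$. Then $m\le0.3\,n/d$.

For $I\subset\{1,\dots,m\}$, let $S_I$ consist of the outward edges of $\partial K_i$, $i\in I$, whose head is not in $\bigcup_{j\in I}\cC_j$. If $I$ contains each index independently with probability $0.1$, each of the $n$ outward edges belongs to $S_I$ with probability at least $0.09$. Hence for some $I$
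\[
|I|-0.45\,|S_I|/d\le(0.03-0.0405)\,n/d\le-n/(100d).
\]
Now apply \eqref{eq:P2} with $j=|I|$, recall that $t\ge q^{0.9/d}$, and sum over the possible values of $|I|$ and $S_I$. The probability of our event is at most $(n+1)4^nq^{-n/(100d)}\le q^{-cn}$.

\smallskip\noindent\emph{W.o.p.\ every cluster meeting $W_0$ has a hull.}
Suppose that $\cC$ has none; in particular it is not a single vertex. Let $v\in W_0\setminus\cC$. A path in $W_0$ from $\cC$ to $v$ crosses some component of $\partial\cC$ an odd number of times. On the event considered above, $v$ therefore lies in a hole of $\cC$.

Apply Lemma \ref{lem:trials} with cubes in $W_0$. W.o.p.\ at least $L/2$ of the $v_j$ are void, so they lie in holes of $\cC$. These holes have disjoint boundaries, because the $v_j$ are far apart. By \eqref{eq:P2} with $j=1$, this has probability at most
\[
2^Lq\Big(\sum_{n\ge1}(2C)^n(1+t)^{-n/2}\Big)^{L/2},
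\]
which is negligible. This proves (i). \qed

\subsection{Proof of part (ii)}

We work under $\nu^\infty$. Take edge-disjoint oriented dual paths in the sheet, of total length $n$ and total horizontal displacement $\Delta$. By \eqref{eq:P1}, the probability that they are all arcs of contours is at most
\begin{equation}\label{eq:path}
(1+t)^{-(n-|\Delta|)/2}.
\end{equation}
In particular, the contours of length less than $R$ form a dilute family of flat objects. We call these contours \emph{short}.

By \eqref{eq:path} and a union bound, w.o.p.\ every contour arc which starts in $\{|y|\le7H\}$ and has $n\ge R$ steps satisfies $|\Delta|\ge n/2$. A whole contour has $\Delta\in\{0,\pm M\}$. Hence every contour meeting $W_0$ is either short, or winds around the cylinder in at most $2M$ steps.

If two winding contours meet $W_0$, then two consecutive ones do. These have opposite orientations, so their total displacement vanishes. By \eqref{eq:path} this has negligible probability. Thus w.o.p.\ at most one winding contour meets $W_0$.

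Call a vertex of $W_0$ \emph{exterior} if no short contour encloses it. Counting crossings along a path in the sheet, we see that two exterior vertices have different colours exactly when the winding contour separates them. The probability that $L/2$ of the vertices $v_j$ of Lemma \ref{lem:trials} are enclosed by short contours is at most $2^L(\sum_nC^nq^{-cn})^{L/2}$, which is negligible. So w.o.p.\ there is a red exterior vertex with $-2H\le y\le-H$, and a grey exterior vertex with $H\le y\le2H$.

It follows that the winding contour exists. Since its length is at most $2M<H$, it lies in $\{|y|\le3H\}$ and has the red exterior vertices below it. In particular its displacement is $+M$. Extending an arc by one step changes $\Delta$ by at most one, so all its arcs with at least $R$ steps have $\Delta>0$. The contour is therefore tight, and it is the interface $\Gamma$.

The grey vertices of $W_0$ below $\Gamma$, and the red ones above $\Gamma$, are enclosed by short contours. The remaining excited vertices are endpoints of edges of $\zeta$. To treat them, write the total weight of a cluster $\cC$ under $\nu_F$ as $q+(e^{h|\cC\cap F|}-1)$, and call $\cC$ marked if it receives the second term. Marked clusters are red. Given the marked clusters, the other edges follow the free random-cluster measure on the remaining vertices. Hence $\zeta$ is stochastically dominated by the edge configuration under $\nu_\emptyset$, and this persists as $N\to\infty$. By (i), the endpoints of $\zeta$ in $W_0$ form a sparse set. \qed

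\section{The mixing time: Proof of Theorem \ref{th:mix}}

Fix $\Lambda$ with $E\ne\emptyset$, the boundary conditions, and $N$ as in Theorem \ref{th:eq}. Let $u$ be given by \eqref{eq:u}. We call a quantity \emph{small} if it is at most
\[
L^C\big(q^{-cR}+q^{CR}\,T^{-1/2}\big).
\]

\begin{prop}\label{prop:step}
For $-4H<k\le4H$, the difference $|\nu_k(u)-\nu_{k-1}(u)|$ is small.
\end{prop}

\begin{prop}\label{prop:ends}
The differences $u(\one)-\nu_{4H}(u)$ and $\nu_{-4H}(u)-u(\zero)$ are small.
\end{prop}

\begin{proof}[Proof of Theorem \ref{th:mix}]
Both $H$ and $|E|$ are at most $L^C$. The two propositions therefore give
\[
|E|\,\big(u(\one)-u(\zero)\big)\le L^{C-ca}+L^{C+C(a+1)}\,T^{-1/2}.
\]
Choose $a=a(d)$ so that the first term is at most $1/L$. Then choose $T=L^\alpha$, with $\alpha=\alpha(d)$, so that the second term is at most $1/L$. The theorem follows from \eqref{eq:couple}.
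\end{proof}

We prove the propositions after two preparatory lemmas.

\subsection{Comparison with the barrier}

Let $\phi$ be a law on edge configurations of $\HH_N$, and let $\pi_e$ be the conditional probability that $e$ is open given all other edges. We say that $\phi$ lies \emph{above} the dynamics if $\pi_e\ge c_e$ almost surely for every $e\in E$. We say that it lies \emph{below} the dynamics if the reverse inequalities hold. In both cases
\begin{equation}\label{eq:dir}
\sum_{e\in E}\phi\big[\pi_e(1-\pi_e)(\nabla_eu)^2\big]\le1/T .
\end{equation}
Indeed, for any constant $\theta$ the left-hand side equals $\phi[(\theta-u)\sum_e(\pi_e-\omega_e)\nabla_eu]$. Recall that $\nabla_eu\ge0$. If $\phi$ lies above, the inner sum is at least $\cL u\ge-1/T$, and we take $\theta=0$. If $\phi$ lies below, it is at most $\cL u\le1/T$, and we take $\theta=1$.

Besides the measures $\nu_F$ we need two families of pure phases. For $G\subset B$, let $\mu^0_G$ be $\nu_\emptyset$ conditioned on all vertices outside $G$ being void. Let $\mu^1_G$ be $\nu_{4H}$ conditioned on all vertices outside $G$ being red.

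Let $\bar u(s)$ be the conditional expectation of $u$ given the state $s$. It is the same function for all these measures. It depends only on $\zeta\cap E$ and on the colours in $\bar\Lambda$, the set of endpoints of $E$. For one of these measures $\mu$, let $\osc_v(s)$ be the maximum of $|\bar u(\tilde s)-\bar u(s)|$ over the states $\tilde s$ in the support of $\mu$ which differ from $s$ only in the colour of $v$ and the edges at $v$. It vanishes for $v\notin\bar\Lambda$.

\begin{lemma}\label{lem:osc}
Let $\mu=\nu_F$ for any $F$, or let $\mu\in\{\mu^0_G,\mu^1_G\}$ with $G\subset\Lambda$ or $\Lambda\subset G\subset B$. Then $\mu(\osc_v)\le q^CT^{-1/2}$ for every $v$.
\end{lemma}

\begin{proof}
Modify $\mu$ by replacing $t$ with $t_c$ on $E$ and by removing the field from $\Lambda$. By \eqref{eq:scales}, this changes all probabilities by a factor at most $C$. Let $\phi$ be the resulting law of $\omega$. Using \eqref{eq:odds}, we check that $\phi$ lies above or below the dynamics.

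Suppose the boundary conditions are free. If $\mu=\mu^0_G$ with $G\subset\Lambda$, then $\pi_e\in\{0,c_e\}$, so $\phi$ lies below. In all other cases no edge of $E$ is forced to be closed. The odds are then at least $t_c/q$, and they equal $t_c$ when the endpoints are connected in $E\setminus e$. So $\phi$ lies above.

Suppose the boundary conditions are wired. If $\mu=\mu^1_G$ with $G\subset\Lambda$, every cluster leaving $\Lambda$ has $r=1$, so $\phi$ lies above. In all other cases every cluster contained in $\Lambda$, other than a vertex forced to be void, has $r=1/q$. Whenever $c_e$ takes its lower value, the cluster of one endpoint of $e$ in $\omega\setminus e$ is contained in $\Lambda$ and misses the other endpoint. So $\phi$ lies below.

Each edge of $E$ is either forced to be closed or satisfies $\pi_e(1-\pi_e)\ge q^{-C}$. For edges of the second kind, \eqref{eq:dir} gives $\mu(\nabla_eu)\le q^CT^{-1/2}$.

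Now generate the red edges of $s$ and $\tilde s$ from the same Bernoulli variables. The two edge configurations differ only at edges incident to $v$ which are not forced to be closed. Hence $\mu(\osc_v)$ is at most the expected oscillation of $u$ over all changes of these edges. Such changes alter probabilities by a factor at most $q^C$, and the lemma follows.
\end{proof}

\subsection{Components of a sparse set}

A component of a sparse set may have far more than $R$ vertices. We need to know that it is thin in every slice.

\begin{lemma}\label{lem:thin}
A sparse set $X$ has the following properties w.o.p.
\begin{enumerate}[(i)]
\item Any two vertices of a connected component of $X$ are at horizontal distance less than $R$.
\item For every connected set $A$ of at most $100R$ vertices, the components of $X$ within distance one of $A$ have, together, at most $R$ vertices in each slice.
\end{enumerate}
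In particular, every component has at most $2R^2$ vertices.
\end{lemma}

\begin{proof}
Let $\cO$ be a dilute family, with constant $c$, which covers $X$ w.o.p. Put $z=q^{-c/2}$ and $b=q^{c/8}$. Fix a slice, and let $\delta(\cdot)$ denote the horizontal distance to it.

A \emph{tree} is a finite rooted tree of distinct objects, each within distance one of its parent, in which every object without children meets the slice. A tree of total size $m$ has weight $z^m$. Let $\Psi(K)$ be the total weight of the trees rooted at $K$. We claim that, if $K$ has size $n$,
\begin{equation}\label{eq:tree}
\Psi(K)\le(ez)^n\,b^{-\delta(K)} .
\end{equation}
This bound implies that, for every vertex $v$,
\begin{equation}\label{eq:tree2}
\sum_{K:\ {\rm dist}(K,v)\le1}\Psi(K)\le\sum_{n\ge1}C^n(ezb^2)^n\,b^{-\delta(v)}\le\tfrac14\,b^{-\delta(v)} .
\end{equation}

We prove \eqref{eq:tree} by induction on the maximal depth allowed. Since $K$ has at most $n$ vertices in each slice, \eqref{eq:tree2} shows that the subtrees which can be attached to $K$ have total weight at most $\frac14\sum_{v\in K}b^{-\delta(v)}\le nb^{-\delta(K)}$. Hence
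\[
\Psi(K)\le z^n\big(\exp(nb^{-\delta(K)})-1_{\{\delta(K)>0\}}\big)\le z^ne^nb^{-\delta(K)},
\]
by convexity of the exponential.

If the component of $v$ reaches a slice at horizontal distance $R$ from $v$, then $\cO$ contains a tree for that slice whose root contains $v$. By \eqref{eq:tree2} this has probability at most $b^{-R}$. A union bound proves (i).

Suppose (ii) fails for a given $A$ and a given slice. Then $\cO$ contains disjoint trees of total size more than $R$, with roots within distance one of $A$. Such a forest, of total size $m$, belongs to $\cO$ with probability at most $z^{2m}\le z^Rz^m$. By \eqref{eq:tree2}, the sum over forests is at most $z^Re^{|A|}$. There are at most $L^CC^R$ relevant choices of $A$ and of the slice, so (ii) holds for large $q$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:step}}\label{sec:step}
\

\smallskip\noindent\emph{Step 1: the coupling.}
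Let $\Gamma(s)$ be the interface of a sample $s$ of $\nu_k$. Let $\Gamma'(s')$ be the interface of a sample $s'$ of $\nu_{k-1}$, translated by $g_2$. For a curve $\gamma$ put $\rho(\gamma)=\max\{\nu_k(\Gamma=\gamma),\nu_{k-1}(\Gamma'=\gamma)\}$, and define
\begin{equation}\label{eq:P}
\bP(s,s')=\frac{\nu_k(s)\,\nu_{k-1}(s')}{\rho(\gamma)}\qquad\text{if }\Gamma(s)=\Gamma'(s')=\gamma .
\end{equation}
All other pairs get mass zero. The marginals of $\bP$ are at most $\nu_k$ and $\nu_{k-1}$, and its total mass is $\sum_\gamma\min\{\nu_k(\Gamma=\gamma),\nu_{k-1}(\Gamma'=\gamma)\}$. By Theorem \ref{th:eq}, adding a negligible mass turns $\bP$ into a coupling. So it suffices to show that $|\bar u(s)-\bar u(s')|$ has small integral with respect to $\bP$.

Let $J$ be the set of corners of the faces of the sheet visited by $\gamma$ or by $\gamma-g_2$. It is connected, and a vertex outside $J$ is on the same side of both curves. Let $J_0$ be the row $\{y=k\}$. Define $D$ as the union of $J$, $J_0$, the vertices whose colours in $s$ and $s'$ differ, and the endpoints of $\zeta\cup\zeta'$. Let $D^*$ be the union of the components of $D$ which meet $\bar\Lambda$. We claim that w.o.p.
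\begin{equation}\label{eq:thinD}
\text{every component of $D^*$ has at most $CR$ vertices in each slice.}
\end{equation}

The union $X$ of the two excited sets is sparse, and $D\cap W_k\cap W_{k-1}\subset X\cup J\cup J_0$. By Lemma \ref{lem:thin}, the components of $X\cup J\cup J_0$ which meet $\bar\Lambda$ lie in $\{|y-k|\le5H\}$. They therefore contain $D^*$.

Such a component is either a single component of $X$, or consists of vertices of $J\cup J_0$ and of components of $X$ within distance one of them. In the second case fix a slice. By Lemma \ref{lem:thin}(i), only the parts of $J$ and $J_0$ within horizontal distance $R+1$ of the slice matter. Each of these two parts is contained in a connected set of at most $100R$ vertices; for $J$ this follows from \eqref{eq:arc}. In both cases Lemma \ref{lem:thin}(ii) gives \eqref{eq:thinD}.

\smallskip\noindent\emph{Step 2: the path.}
Order the vertices lexicographically by $(x,y)$, with $0\le x<M$. List the components of $D^*$ in the order of their first vertices, and list the vertices of each component in increasing order. For $v\in D^*$, let $D_v$ be its component and let $A_v$ be the set of vertices listed before $v$.

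Let $\xi_v$ be the state which agrees with $s'$ inside $A_v$, agrees with $s$ outside $A_v$, and has no grey edge in $\partial A_v$. Define $\bar\xi_v$ in the same way with $s$ and $s'$ exchanged. The first of the states $\xi_v$ is $s$. Adding $v$ to $A_v$ changes only the colour of $v$ and the edges at $v$. After the last addition, the state agrees with $s'$ on $\bar\Lambda$. Hence
\begin{equation}\label{eq:tel}
|\bar u(s)-\bar u(s')|\le\sum_{v\in D^*\cap\bar\Lambda}\osc_v(\xi_v).
\end{equation}

The row $J_0$ is a connected subset of $D$, so $A_v\cap J_0$ is one of its $M+1$ initial segments. Put
\[
F=F_k\setminus(A_v\cap J_0),\qquad \bar F=F_{k-1}\cup(A_v\cap J_0).
\]

Call an edge of $\partial A_v$ a \emph{cut edge} if both its endpoints are in $D$. Cut edges lie in $D_v$, within horizontal distance one of the slice of $v$ or of the slice $x=0$. Under \eqref{eq:thinD} there are at most $CR$ of them. All deleted grey edges are cut edges. Any other edge of $\partial A_v$ has an endpoint with the same colour in $s$ and $s'$, so the exchange does not alter its total contribution to $e(V)$ in the two states. After the deletions, the rank is additive over $A_v$ and its complement. Therefore
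\[
w_{F_k}(s)\,w_{F_{k-1}}(s')\le q^{CR}\,w_F(\xi_v)\,w_{\bar F}(\bar\xi_v).
\]
Since $F\cup\bar F=F_k$ and $F\cap\bar F=F_{k-1}$, inequality \eqref{eq:ZZ} gives
\begin{equation}\label{eq:weight}
\bP(s,s')\le q^{CR}\,\frac{\nu_F(\xi_v)\,\nu_{\bar F}(\bar\xi_v)}{\rho(\gamma)} .
\end{equation}

\smallskip\noindent\emph{Step 3: recovering the pair.}
We claim that, given $(v,\gamma,\xi_v,\bar\xi_v)$, there are at most $C^R$ possible pairs $(s,s')$ satisfying \eqref{eq:thinD}.

The definition of $D$ is symmetric in the two states at each vertex. So membership in $D$ can be read off $(\gamma,\xi_v,\bar\xi_v)$, except at endpoints of deleted edges. Explore $D_v$ from $v$ by a fixed breadth-first search. Whenever the search reaches a vertex within horizontal distance two of the slice of $v$ or of $x=0$, supply one symbol. This symbol says which neighbours of the vertex lie in $D$, and which of its edges were deleted from $\zeta$ and from $\zeta'$.

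At most $CR$ symbols are needed, from an alphabet of size at most $C$. They determine $D_v$ and the deleted edges. These in turn determine $D$, then $A_v$, and finally $(s,s')$.

\smallskip\noindent\emph{Step 4: recovering the interface.}
To deal with the denominator in \eqref{eq:weight}, we show that each of $\xi_v$ and $\bar\xi_v$ nearly determines $\gamma$.

For a state $\xi$, let $\List(\xi)$ be the set of closed dual paths in $\{|y-k|\le3H\}$, of length at most $2M$, which consist of at most four pieces of the following types:
\begin{itemize}
\item an arbitrary path of at most $20R$ steps;
\item an arc of a contour of $\xi$, possibly translated by $g_2$.
\end{itemize}
An arc of a contour is determined by its first edge and its length. Hence $|\List(\xi)|\le\ell$, where $\ell=L^CC^R$.

Remove from $\gamma$ the two arcs which \eqref{eq:arc} provides for the slice of $v$ and for the slice $x=0$. At most two arcs remain. Since $J$ is a connected subset of $D$, the part of $J$ along each remaining arc lies entirely inside or entirely outside $A_v$. On that part, each of $\xi_v,\bar\xi_v$ has either the colours of $s$ or those of $s'$. It follows that
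\[
\gamma\in\List(\xi_v)\cap\List(\bar\xi_v).
\]

Let $r_{\bar F}(\gamma)=\nu_{\bar F}\{\xi:\gamma\in\List(\xi)\}$, so that $\sum_\gamma r_{\bar F}(\gamma)\le\ell$. The curves with $r_{\bar F}(\gamma)>\ell q^R\rho(\gamma)$ have total $\rho$-mass at most $q^{-R}$. The $\bP$-mass of a curve $\gamma$ is at most $\rho(\gamma)$. So w.o.p.
\begin{equation}\label{eq:markov}
r_{\bar F}(\gamma)\le\ell\,q^R\rho(\gamma)\quad\text{for all $M+1$ possible sets }\bar F .
\end{equation}

\smallskip\noindent\emph{Step 5: conclusion.}
Let $\cG$ be the event that \eqref{eq:thinD} and \eqref{eq:markov} hold. Fix $v$, an initial segment $I$ of $J_0$, and a state $\xi$. The segment $I$ determines $F$ and $\bar F$. By \eqref{eq:weight} and Steps 3 and 4,
\[
\bP\big(\cG,\ v\in D^*,\ A_v\cap J_0=I,\ \xi_v=\xi\big)\le q^{CR}\,\nu_F(\xi)\sum_\gamma\frac{r_{\bar F}(\gamma)}{\rho(\gamma)}\le L^Cq^{CR}\,\nu_F(\xi),
\]
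where the sum is over those $\gamma\in\List(\xi)$ which satisfy \eqref{eq:markov}.

Insert this bound in \eqref{eq:tel}, sum over $v\in\bar\Lambda$ and over $I$, and apply Lemma \ref{lem:osc}. The integral of $|\bar u(s)-\bar u(s')|$ over $\cG$ is at most $L^Cq^{CR}T^{-1/2}$. Since $\bP(\cG^c)$ is negligible, the proposition follows. \qed

\subsection{Proof of Proposition \ref{prop:ends}}
\

\smallskip\noindent\emph{Step 1: $\bar u$ is almost constant in a pure phase.}
Under $\mu^0_G$, the set of non-void vertices is sparse. Indeed, the edge configuration is dominated by that of $\nu_\emptyset$, to which Theorem \ref{th:eq}(i) applies. The isolated vertices of $G$ are red independently with probability $1/q$, so the red ones form a dilute family of solid objects of size $2d$.

Under $\mu^1_G$, the set of grey vertices is sparse. By positive association it is dominated by the set of grey vertices of $B$ under $\nu_{4H}$. These are excited whenever the interface exists, so Theorem \ref{th:eq}(ii) applies.

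Let $\mu$ be one of these two measures, with $G\subset\Lambda$ or $\Lambda\subset G$. Let $s,s'$ be independent samples of $\mu$, and let $\bP$ be their joint law. Define $D$ as in Section \ref{sec:step}, but without $J$ and $J_0$. Then $D$ is sparse, so the event $\cG$ that \eqref{eq:thinD} holds has overwhelming probability.

Steps 2 and 3 of that section apply with no interface and no change of field, and $\xi_v,\bar\xi_v$ satisfy the conditioning which defines $\mu$. Thus on $\cG$ we have $\mu(s)\mu(s')\le q^{CR}\mu(\xi_v)\mu(\bar\xi_v)$, and $(v,\xi_v,\bar\xi_v)$ has at most $C^R$ preimages. Summing over $\bar\xi_v$ gives $\bP(\cG,\ v\in D^*,\ \xi_v=\xi)\le q^{CR}\mu(\xi)$. By \eqref{eq:tel} and Lemma \ref{lem:osc},
\begin{equation}\label{eq:const}
\mu\big(|\bar u-\mu(\bar u)|\big)\quad\text{is small.}
\end{equation}

\smallskip\noindent\emph{Step 2: shrinking the domain.}
For $i\in\{0,1\}$ and $v\in G$, the measure $\mu^i_{G\setminus v}$ is $\mu^i_G$ conditioned on $v$ being void ($i=0$) or red ($i=1$). This event depends only on the state and has probability at least $q^{-C}$. By \eqref{eq:const}, $|\mu^i_G(u)-\mu^i_{G\setminus v}(u)|$ is small. Remove the vertices of $B\setminus\Lambda$ one at a time, and then those of $\Lambda$. We find that $|\mu^i_B(u)-\mu^i_\emptyset(u)|$ is small.

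Clearly $\mu^0_\emptyset(u)=u(\zero)$. Under $\mu^1_\emptyset$ the edges are independent, with odds $t$. Force the edges of $E$ to be open one at a time. Replacing $t$ with $t_c$ on $E$ changes probabilities by a bounded factor, and makes each of these product measures lie above the dynamics. By \eqref{eq:dir}, each edge changes the average of $u$ by at most $q^CT^{-1/2}$. We conclude that
\begin{equation}\label{eq:B}
\mu^0_B(u)-u(\zero)\quad\text{and}\quad u(\one)-\mu^1_B(u)\quad\text{are small.}
\end{equation}

\smallskip\noindent\emph{Step 3: the extreme positions of the barrier.}
Under $\nu_{-4H}$, the cube $B$ carries no field and w.o.p.\ lies above the interface. Let $G$ be the set of vertices of $B$ which are not joined to $B^c$ by an open path. An open path in $B$ consists of excited vertices, so $\bar\Lambda\subset G$ w.o.p.\ by Lemma \ref{lem:thin}. Given $G$, the edges inside it have the same law as under $\mu^0_G$, and $\mu^0_G(u)\le\mu^0_B(u)$. Hence $\nu_{-4H}(u)\le\mu^0_B(u)$, up to a negligible error.

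Under $\nu_{4H}$, the cube $B$ lies below the interface w.o.p. Let $Y$ be the union of those connected components of the set of grey vertices which meet $B^c$. Let $G$ be the set of vertices of $B$ at distance at least two from $Y$. Again $\bar\Lambda\subset G$ w.o.p.\ by Lemma \ref{lem:thin}. All outer neighbours of $G$ are red, and changing the configuration inside $G$ does not change $Y$. Given $G$, the configuration inside it therefore has the same law as under $\mu^1_G$. By \eqref{eq:odds}, $\mu^1_G(u)\ge\mu^1_B(u)$. Hence $\nu_{4H}(u)\ge\mu^1_B(u)$, up to a negligible error.

Together with \eqref{eq:B}, these two bounds prove the proposition. \qed

\end{document}
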